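\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cob}{\mathbf{\Omega}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\ad}{\operatorname{ad}}

\title{A counterexample to Anick's conjecture on loop spaces of finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2010]{55P35, 57T30, 55P60, 55Q15}
\keywords{cobar construction, based loop space, product decomposition, Anick's conjecture}

\begin{document}

\begin{abstract}
Anick conjectured that the loop space of a simply connected finite complex splits, at all but finitely many primes, as a product of spheres, loop spaces of spheres, and certain torsion spaces of Cohen, Moore and Neisendorfer. We construct an $18$-dimensional complex whose loop space has no such splitting at any prime. In fact, at no prime is it the product of a space with torsion-free homology and a rationally trivial space. The main step is a chain homotopy on Adams' cobar construction, which we obtain by representing the rigidification of a simplicial set by triangular matrices.
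\end{abstract}

\maketitle

\section{Introduction}

In 1979, F. Cohen, J. Moore and J. Neisendorfer began to study torsion in homotopy groups by splitting loop spaces into products \cite{CMN79}. Their work on Moore spaces produced two families of rationally trivial factors, denoted $S^{2m+1}\{p^r\}$ and $T^{2m+1}\{p^r\}$. C. McGibbon and C. Wilkerson later showed that the loop space of a rationally elliptic finite complex is, at almost every prime, a product of spheres and loop spaces of spheres \cite{McWi86}. For a general finite complex torsion factors cannot be avoided, because its loop space homology may have torsion at every prime \cite{An86}, \cite{Av86}.
\medskip

In 1992, D. Anick proposed that these factors suffice \cite{An92}. \textit{Anick's conjecture} asserts that if $X$ is a simply connected finite complex then, for all but finitely many primes $p$, the localization $\Omega X_{(p)}$ is homotopy equivalent to a finite type product of spaces of the form
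$$S^{2m-1}, \qquad \Omega S^{2m+1}, \qquad S^{2m+1}\{p^r\}, \qquad T^{2m+1}\{p^r\}.$$
See \cite{StVy25} for a recent account. To our knowledge the conjecture has remained open. In this article we disprove it.
\medskip

Call a space \textit{rationally trivial} if its homotopy groups are torsion groups. The first two families above have torsion-free homology and the last two are rationally trivial. Hence the following theorem, proven in section 3, contradicts the conjecture. It also shows that no enlargement of the list by spaces of these two kinds can repair it.

\begin{theorem}\label{main}
There is a simply connected finite CW complex $X$ of dimension $18$ such that the following hold for every prime $p$.
\begin{enumerate}
\item[(a)] $\Omega X_{(p)}$ is not homotopy equivalent to a product $Z\times Z'$ in which $H_*(Z;\Z_{(p)})$ is torsion-free and $Z'$ is rationally trivial.
\item[(b)] The Hopf algebra $H_*(\Omega X;\Z_{(p)})/\mathrm{torsion}$ has a primitive element which is not in the Hurewicz image of $\pi_*(\Omega X)\otimes\Z_{(p)}$.
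\end{enumerate}
There is also a closed simply connected smooth manifold with properties (a) and (b) for every $p$.
\end{theorem}

The difficulty is to impose a relation at each of infinitely many primes using finitely many cells. We borrow a device from G. Higman's work on subgroups of finitely presented groups \cite{Hi61}. The kernel of a homomorphism $G\to Q$ of finitely presented groups is the intersection of two copies of $G$ in $G\times Q$, namely $G\times 1$ and the graph. Adjoin elements $s$ and $t$ which centralize these two copies, and set a given $g\in G$ equal to $[t,s]$. Then finitely many relations force $g$ to commute with the whole kernel. We build $X$ in the same way, with spheres in place of $s$ and $t$.
\medskip

One must then show that these relations do not destroy too much. For this we use the idea behind M. Rivera's proof of Adams' cobar theorem \cite{Ri19} (see also \cite{RiZe18}), which is to compare the cobar construction with the chains on $\fC(K)$, where $\fC$ is the left adjoint of the homotopy coherent nerve. Since $\fC$ preserves pushouts, a representation of the simplicial monoid $\fC(K)$ can be defined piece by piece, like a representation of a fundamental group. Rivera's comparison map transfers it to the cobar construction. We apply this to a representation by $3\times 3$ triangular matrices, whose corner entry is the chain homotopy we need.
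\medskip

Several positive results support the conjecture in special cases. Besides the elliptic case, decompositions are known for large classes of two-cones \cite{An89a}, \cite{An92}, and for moment-angle complexes and many other polyhedral products \cite{StVy25}. For any simply connected finite $X$ and large $p$, the algebra $H_*(\Omega X;\F_p)$ is an enveloping algebra \cite{An89b}, \cite{Ha92}. The result closest to (b) is due to J. Scott \cite{Sc03}: for large $p$, the Hopf algebra in (b) is the enveloping algebra of its primitives, and the primitives modulo the Hurewicz image form a torsion group. Theorem \ref{main} shows that discarding finitely many primes does not remove this group.

\section{Preliminaries}

\subsection{Cobar construction and rigidification}
Coefficients are in $\Z$ unless indicated. A simplicial set is \textit{$1$-reduced} if it has one vertex and no non-degenerate edges. We use the same symbol for a simplicial set and its realization, and put $S^k=\Delta^k/\partial\Delta^k$.

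For a $1$-reduced $K$, let $\Cob(K)$ be the cobar construction \cite{Ad56} of the normalized chains $C_*(K)$. It is the free graded algebra with a generator $[\sigma]$ of degree $m-1$ for each non-degenerate $m$-simplex $\sigma$ with $m\geq 2$. Its differential is
\begin{equation}\label{diff}
D[\sigma]=\sum_{i=0}^m\pm[d_i\sigma]+\sum_{i=2}^{m-2}\pm[\sigma|_{[0,\dots,i]}]\,[\sigma|_{[i,\dots,m]}],
\end{equation}
where degenerate simplices count as zero. All augmentations are denoted by $\varepsilon$.

Let $\fC$ be the rigidification functor, that is, the left adjoint of the homotopy coherent nerve. If $K$ is $1$-reduced, $\fC(K)$ is a connected simplicial monoid, whose product we write in the order of concatenation. Being a left adjoint, $\fC$ sends pushouts of $1$-reduced simplicial sets to pushouts of simplicial monoids.

\begin{proposition}[Section 3 of \cite{Ri19}]\label{rivera}
For $1$-reduced $K$ there is a natural quasi-isomorphism of dg algebras $\psi:\Cob(K)\to C_*(\fC(K))$. The simplicial monoid $\fC(K)$ is naturally weakly equivalent to the singular complex of the Moore loop space $\Omega K$.
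\end{proposition}

\begin{remark}
The second statement is given in \cite{Ri19} for Kan complexes. For a general $1$-reduced $K$, take a functorial weak equivalence $K\to K'$ to a $1$-reduced Kan complex. The cobar construction preserves quasi-isomorphisms of simply connected $\Z$-free coalgebras. So $\fC(K)\to\fC(K')$ is a homology isomorphism of connected monoids, and hence a weak equivalence.
\end{remark}

We therefore use $\Cob(K)$ to compute the homology and cohomology of $\Omega K$, and similarly for pairs.

The simplicial category $\fC(\Delta^{k+1})$ is obtained from $\fC(\partial\Delta^{k+1})$ by attaching the cube $(\Delta^1)^{\times k}$ along its boundary. Thus $\fC(S^{k+1})$ is the free simplicial monoid on the pointed simplicial set $(\Delta^1)^{\times k}/\partial$. Let $M_k$ be the reduced free simplicial abelian group on this pointed simplicial set. Its homotopy is $\Z$, concentrated in degree $k$. There is a canonical homomorphism
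$$\mu:\fC(S^{k+1})\to (M_k,+),$$
whose linear extension sends a generator of $H_k(\Omega S^{k+1})$ to a generator $\iota_k$ of $\pi_k(M_k)$.

\subsection{Attaching simplices}\label{attach}
We enlarge $1$-reduced simplicial sets in two ways.

The first is to attach a simplex $\sigma$ to $K$ along a horn $\Lambda^m_k$ with $m\geq 3$. This adds the generators $[\sigma]$ and $[d_k\sigma]$. By \eqref{diff}, $D[\sigma]$ is $\pm[d_k\sigma]$ plus an element of $\Cob(K)$. Hence a dg algebra map out of $\Cob(K)$ has a unique extension with any prescribed value on $[\sigma]$.

The second is to kill a class in $\pi_4(K)=\pi_3(\Omega K)$. Suppose the class is represented by a $4$-simplex $\omega$ with all faces at the base point. Let $L=K\cup_\omega\Delta^5$, where the new simplex has $0$-th face $\omega$ and all other faces at the base point. Then $\Cob(L)$ is obtained from $\Cob(K)$ by freely adjoining a generator $e$ of degree $4$, with $De=\pm[\omega]$. We choose the sign of $e$ so that $De$ represents the Hurewicz image of $\omega$ in $H_3(\Omega K)$.

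In this situation define a linear map of degree $-4$
$$\nabla:\Cob(L)\to\Cob(L)$$
by $\nabla(ue)=u$, and by $\nabla=0$ on words which do not end in $e$. This is an analogue of a Fox derivative \cite{Fo53}. The differential of a generator has no constant term and does not involve $e$, so $\nabla$ commutes with $D$. Moreover
\begin{equation}\label{fox}
\nabla(uv)=u\,\nabla(v)+\nabla(u)\,\varepsilon(v), \qquad \nabla(\Cob(K))=0 .
\end{equation}
In particular, the map induced by $\nabla$ on homology factors through $H_*(\Omega L,\Omega K)$.

\subsection{Samelson products and Bocksteins}
Let $h:\pi_*(\Omega K)\to H_*(\Omega K)$ be the Hurewicz map and $\bar h$ its reduction modulo a prime $p$. Both send Samelson products to graded commutators and take values in the primitive elements. We write $[u,v]=\ad(u)v$ for both kinds of brackets.

The Bockstein $\beta$ is a derivation of $H_*(\Omega K;\F_p)$. In characteristic $p$, commuting operators $l$ and $r$ satisfy $(l-r)^{p-1}=\sum_i l^ir^{p-1-i}$. Hence, for $x$ of even degree,
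\begin{equation}\label{cmn}
\beta(x^p)=\sum_{i=0}^{p-1}x^i(\beta x)x^{p-1-i}=\ad(x)^{p-1}(\beta x).
\end{equation}
This identity plays a central role in \cite{CMN79}.

\section{Proof of the main theorem}

We construct $X$ and, for each prime $p$, a class $x\in H_*(\Omega X;\F_p)$. We show that $\beta(x^p)$ is the mod $p$ Hurewicz image of a homotopy class, but not of one of finite order. Theorem \ref{main} will follow from these two facts.

We begin with a finitely presented module which has torsion at every prime. Examples of this kind, and their use in loop space homology, go back to \cite{FGL86}, \cite{An86} and \cite{Av86}. Let
$$\Lambda=\Z\langle a,b,c\rangle\otimes\Z\langle a',b',c'\rangle,$$
with all six letters in degree $2$. Let $J\subset\Lambda$ be the left ideal generated by
$$r_1=a-a',\quad r_2=b-b',\quad r_3=c-c',\quad r_4=ab-ba-b^2,\quad r_5=ac,\quad r_6=ca.$$

\begin{proposition}\label{algebra}
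Let $p$ be a prime and $w=cb^{p+1}c$. Then $pw\in J$. There is a linear map $\eta:\Lambda\to\Z$, vanishing outside the degree of $w$, such that $\eta(w)=1$ and $\eta(J)\subset p\Z$.
\end{proposition}

\begin{proof}
The intersection $J\cap\Z\langle a,b,c\rangle$ is a two-sided ideal of $\Z\langle a,b,c\rangle$. Indeed, if $v$ lies in it then $va=vr_1+a'v\in J$, and similarly for $b$ and $c$. Modulo this ideal we have $ab^p=b^pa+pb^{p+1}$, and so
$$0=cab^pc=cb^pac+pw=pw.$$

Let $A=\F_p\langle a,b,c\rangle/(r_4,r_5,r_6)$. It is a left $\Lambda$-module, with unprimed letters acting by left multiplication and primed letters by right multiplication. The map $\lambda\mapsto\lambda\cdot 1$ vanishes on $J+p\Lambda$. Now let $A$ act on $\F_p[u]$ as follows: $a$ acts as $u^2\,d/du$, $b$ acts as multiplication by $u$, and $c$ sends a polynomial to its coefficient of $u^{p+1}$, regarded as a constant polynomial. The three relations hold, the last one because $a(u^p)=0$. Since $w(u^{p+1})=1$, we conclude that $w\notin J+p\Lambda$. Choose a homogeneous $\F_p$-valued functional on $\Lambda$ which vanishes on $J$ and is $1$ on $w$, and lift it to $\Z$ on the basis of monomials.
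\end{proof}

We now construct three spaces $E$, $Y$ and $X$. None of them depends on a prime.

Let $B=(S^3\vee S^3\vee S^3)^{\times 2}$. Then $H_*(\Omega B)=\Lambda$, and the six letters are the Hurewicz images of classes in $\pi_2(\Omega B)$, to which we give the same names. The Samelson product of a primed and an unprimed class is zero. By the Jacobi identity, any map $B\to K$ therefore makes $\pi_*(\Omega K)$ a left $\Lambda$-module, with each letter $l$ acting as $\ad(l)$.

Let $E_0=B\vee S^4$. Denote by $g$ both the non-degenerate $4$-simplex of $S^4$ and its class in $\pi_3(\Omega E_0)$. Attach three $7$-cells and three $9$-cells to $E_0$ to kill $r_1\cdot g,\dots,r_6\cdot g$. Let $E$ be the simplicial set of singular simplices of the resulting complex which send their $1$-skeleton to the base point. It is a $1$-reduced Kan complex containing $E_0$, and $J\cdot g=0$ in $\pi_*(\Omega E)$. Put
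$$Y_0=E_0\cup_g\Delta^5,\qquad Y=E\cup_g\Delta^5,$$
and let $f:E\to Y$ be the inclusion. From now on $\nabla$ denotes the operator on $\Cob(Y)$ defined in \ref{attach}, as well as the maps it induces on homology.

The inclusion $B\to Y_0$ is a weak equivalence, and the six attaching maps become null-homotopic in $Y_0$. Hence $Y$ is homotopy equivalent to the wedge of $B$ with three $7$-spheres and three $9$-spheres. Each sphere is the union of one of the six cells with a null-homotopy in $Y_0$ of its attaching map. Let $z_1,\dots,z_6\in H_*(\Omega Y)$ be the corresponding Hurewicz classes. Since $\Cob$ sends wedges to free products, the K\"unneth theorem gives
$$U:=H_*(\Omega Y)=\Lambda * \Z\langle z_1,\dots,z_6\rangle .$$
This is a free abelian group of finite type, concentrated in even degrees, and $H^*(\Omega Y)$ is its graded dual.

Next, form the pushout
$$X_0=(E\times Y)\cup(E\times S^3)\cup(E\times S^2).$$
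Here $E\times *\subset E\times S^3$ is glued to the graph of $f$ in $E\times Y$, and $E\times *\subset E\times S^2$ is glued to $E\times *\subset E\times Y$. We regard $E$ as the subspace $E\times *$ of $E\times Y$. Let $t\in\pi_2(\Omega X_0)$ and $s\in\pi_1(\Omega X_0)$ be the classes of $*\times S^3$ and $*\times S^2$. The first projections of the three pieces define a retraction $q:X_0\to E$, and $q_*s=q_*t=0$.

Apply the small object argument to $q$, using horns of dimension at least $3$. This gives a weak equivalence $X_0\subset X_1$ and an extension $q:X_1\to E$ with the right lifting property for these horns. Then $X_1$ is $1$-reduced. It is a Kan complex, since $E$ is one and horns of dimension at most $2$ have degenerate fillers. Represent $g-[t,s]$ by a $4$-simplex $\omega$ of $X_1$ with all faces at the base point. The simplex $q(\omega)$ is homotopic to $g$, so after lifting a homotopy we may assume that $q(\omega)=g$. Define
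$$X=X_1\cup_\omega\Delta^5 .$$
Thus $g=[t,s]$ in $\pi_3(\Omega X)$. Since $E$ and $Y$ are homotopy equivalent to finite complexes of dimension $9$, $X$ is homotopy equivalent to a simply connected finite complex of dimension $18$. The map $fq$ extends to
$$\rho:X\to Y$$
by sending the new $5$-simplex of $X$ to that of $Y$. Note that $\rho|_E=f$.

For the rest of the section fix a prime $p$, let $w$ and $\eta$ be as in Proposition \ref{algebra}, and put $n=p+5$. The class $w\cdot g$ has degree $2n-1$.

\begin{proposition}\label{classes}
There exist a primitive class $x\in H_{2n}(\Omega E;\F_p)$ and classes $z\in\pi_{2n}(\Omega Y)$ and $\xi\in H^{2n}(\Omega Y)$ such that
\begin{enumerate}
\item[(i)] $\beta x=\bar h(w\cdot g)$ and $f_*x=\bar h(z)$,
\item[(ii)] $\langle\xi,h(z)\rangle=-1$, and
\item[(iii)] $p\,\xi$ and the cup power $\xi^p$ lie in the image of $\nabla^*:H^{*-4}(\Omega Y)\to H^{*}(\Omega Y)$.
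\end{enumerate}
\end{proposition}

\begin{proof}
Let $\lambda\in\Lambda$ be homogeneous. Since $g$ vanishes in $Y_0$, there is a class $\hat\lambda\in\pi_*(\Omega Y_0,\Omega E_0)$ with boundary $\lambda\cdot g$. We first show that
\begin{equation}\label{rel}
\nabla h(\hat\lambda)=\lambda .
\end{equation}
The map $H_*(\Omega E_0)\to H_*(\Omega Y_0)=\Lambda$ is onto, so a class in $H_*(\Omega Y_0,\Omega E_0)$ is determined by its boundary. We may therefore assume that $\lambda=l_1\cdots l_k$ is a monomial. Represent its letters by cycles in $\Cob(B)$. The boundary of the chain $\ad(l_1)\cdots\ad(l_k)e$ is $\ad(l_1)\cdots\ad(l_k)De$, which represents $h(\lambda\cdot g)$. So this chain represents $h(\hat\lambda)$. Its only term ending in $e$ is $l_1\cdots l_ke$, which proves \eqref{rel}.

With suitable orientations, $z_i$ and $h(\hat r_i)$ have the same image in $H_*(\Omega Y,\Omega E)$. Hence $\nabla z_i=r_i$.

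Represent $\hat w$ by a map $(D^{2n},S^{2n-1})\to(\Omega Y,\Omega E)$. Since $pw\in J$, its restriction to $S^{2n-1}$ extends to a map $P\to\Omega E$, where $P=S^{2n-1}\cup_p e^{2n}$. Let $x$ be the image of the mod $p$ homology class of $e^{2n}$. It is primitive, because that class is primitive in $H_*(P;\F_p)$ for degree reasons. The two maps glue to a map $P\cup_{S^{2n-1}}D^{2n}\to\Omega Y$. Its domain is homotopy equivalent to $S^{2n}$, with fundamental cycle $e^{2n}-pD^{2n}$. Let $z$ be its homotopy class. Then (i) holds, and \eqref{rel} gives
\begin{equation}\label{nablaz}
\nabla h(z)=-pw .
\end{equation}

Let $V$ be the free left $\Lambda$-module on $z_1,\dots,z_6$. The six letters act on the tensor algebra $T(V)$ by derivations. The smash product $T(V)\otimes\Lambda$, in which $lv-vl=l\cdot v$ for each letter $l$ and each $v\in V$, has the universal property of the free product $U$. We identify the two. Then $V$ consists of primitive elements, and $U$ is spanned by products $v_1\cdots v_j\lambda$ with $v_i\in V$ and $\lambda\in\Lambda$. By \eqref{fox} we have $\nabla(\Lambda)=0$ and $\nabla(l\cdot v)=l\,\nabla v$. Hence $\nabla(V)=J$, and for $j\geq 1$
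\begin{equation}\label{nablaU}
\nabla(v_1\cdots v_j\lambda)=\varepsilon(\lambda)\,v_1\cdots v_{j-1}\nabla(v_j).
\end{equation}
By Proposition \ref{algebra}, the functional $\xi_0=\frac1p\,\eta\circ\nabla$ on $V$ takes integer values. It is concentrated in degree $2n$. For $k\geq1$ define functionals $\gamma_k$ and $\phi_k$ on $U$ by
\begin{align*}
\gamma_k(v_1\cdots v_k\lambda)&=\xi_0(v_1)\cdots\xi_0(v_k)\,\varepsilon(\lambda),\\
\phi_k(v_1\cdots v_{k-1}\lambda)&=\xi_0(v_1)\cdots\xi_0(v_{k-1})\,\eta(\lambda),
\end{align*}
and by zero on products with any other number of factors from $V$. Formula \eqref{nablaU} gives $\nabla^*\phi_k=p\,\gamma_k$.

Put $\xi=\gamma_1$. The cup product is dual to the coproduct of $U$, and the $v_i$ are primitive of even degree, so $\xi^k=k!\,\gamma_k$. Therefore
$$p\,\xi=\nabla^*\phi_1,\qquad \xi^p=(p-1)!\,\nabla^*\phi_p ,$$
which proves (iii). Finally, \eqref{nablaz} gives $\langle p\,\xi,h(z)\rangle=\eta(-pw)=-p$, which proves (ii).
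\end{proof}

The operator $\nabla$ vanishes on $\Cob(E)$. The next result says that, up to homotopy, it also vanishes on $\Cob(X)$, even though $\rho$ hits the $5$-simplex which $\nabla$ detects.

\begin{theorem}\label{null}
The chain map $\nabla\circ\Cob(\rho):\Cob(X)\to\Cob(Y)$ is null-homotopic.
\end{theorem}

\begin{proof}
Let $R=\Z[\fC(Y)]$ be the simplicial monoid ring, and consider the simplicial ring of matrices
$$\mathcal{M}=\begin{pmatrix}R&R\otimes M_2&R\otimes M_2\otimes M_1\\0&R&R\otimes M_1\\0&0&\Z\end{pmatrix},$$
where tensor products are taken degreewise. Let $N$ be its normalized chain complex, a dg algebra under the shuffle product. As a complex, $N$ is the direct sum of its entries $N_{ij}$. We have $N_{11}=C_*(\fC(Y))$, and $N_{33}=\Z$ is concentrated in degree $0$. By the Eilenberg--Zilber theorem, $H_*(N_{13})$ is the free left $U$-module on the product $\iota_2\iota_1$ of the classes $\iota_2\in H_2(N_{12})$ and $\iota_1\in H_1(N_{23})$.

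We write $e$ also for the generator of $\Cob(X)$ given by the new $5$-simplex, so that $\Cob(\rho)(e)=e$. We prove two claims.
\medskip

\noindent\textit{Claim 1}: There is a dg algebra map $\theta:\Cob(X_1)\to N$ with $\theta_{11}=\psi\circ\Cob(fq)$, such that $\theta(De)$ is homologous to a cycle $\kappa\in N_{13}$ representing $\pm\iota_2\iota_1$.
\medskip

\noindent\textit{Claim 2}: The chain map $\Cob(X)\to N_{13}$ given by $u\mapsto\psi(\nabla\Cob(\rho)u)\,\kappa$ is null-homotopic.
\medskip

These imply the theorem. Indeed, up to a shift of degrees, $v\mapsto\psi(v)\kappa$ is a quasi-isomorphism $\Cob(Y)\to N_{13}$ between bounded below complexes of free abelian groups. It is therefore a chain homotopy equivalence.
\medskip

\noindent\textit{Proof of Claim 1:} We define a homomorphism $\Theta$ from $\fC(X_0)$ to the multiplicative monoid of $\mathcal M$. For a simplex $u$ of the rigidification of any of the three pieces of $X_0$, put $u_1=\fC(fq)(u)\in\fC(Y)$. Let $u_2$ be the image of $u$ under the second projection of that piece. On $\fC(E\times Y)$, $\fC(E\times S^3)$ and $\fC(E\times S^2)$, define $\Theta(u)$ to be, respectively,
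$$\begin{pmatrix}u_1&0&0\\0&u_2&0\\0&0&1\end{pmatrix},\qquad
\begin{pmatrix}u_1&u_1\otimes\mu(u_2)&0\\0&u_1&0\\0&0&1\end{pmatrix},\qquad
\begin{pmatrix}u_1&0&0\\0&1&1\otimes\mu(u_2)\\0&0&1\end{pmatrix}.$$
Each formula is a homomorphism of simplicial monoids, because $\mu$ takes products to sums. On the graph of $f$, the first two formulas both give $\mathrm{diag}(u_1,u_1,1)$. On $E\times *$, the first and third both give $\mathrm{diag}(u_1,1,1)$. Since $\fC$ preserves pushouts, they define $\Theta$ on $\fC(X_0)$.

Extend $\Theta$ linearly, pass to normalized chains, and precompose with $\psi$. The result is a dg algebra map $\theta:\Cob(X_0)\to N$, and $\theta_{11}=\psi\circ\Cob(fq)$ by naturality of $\psi$. The simplicial set $X_1$ is built from $X_0$ by filling horns. By \ref{attach}, we may extend $\theta$ over each filler $\sigma$ by sending $[\sigma]$ to $\psi[fq\sigma]\in N_{11}$. The formula for $\theta_{11}$ persists, by uniqueness of such extensions.

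The second and third matrices show that $\theta_*h(t)=\pm\iota_2\in H_2(N_{12})$ and $\theta_*h(s)=\pm\iota_1\in H_1(N_{23})$. The first shows that $\theta_*h(g)$ is the class $h(f_*g)\in H_3(N_{11})$, which is zero. The cycle $De$ represents $h(g)-h(t)h(s)+h(s)h(t)$, and $N_{23}N_{12}=0$. Hence $\theta(De)$ represents $\pm\iota_2\iota_1\in H_3(N_{13})$. \hfill$\Box$
\medskip

\noindent\textit{Proof of Claim 2:} Choose $\nu\in N$ of degree $4$ with $d\nu=\theta(De)-\kappa$. The entries of $\nu$ may be chosen independently, and $\theta_{11}(De)=d\psi(e)$, so we may take $\nu_{11}=\psi(e)$. Extend $\theta$ to a map of graded algebras $\theta:\Cob(X)\to N$ by setting $\theta(e)=\nu$. Then
$$\theta_{11}=\psi\circ\Cob(\rho),\qquad\theta_{33}=\varepsilon,$$
the latter because all generators have positive degree.

The difference $\delta=\theta D-d\theta$ satisfies
$$\delta(uv)=\delta(u)\theta(v)+(-1)^{|u|}\theta(u)\delta(v).$$
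It vanishes on $\Cob(X_1)$, and $\delta(e)=\kappa$. So its value on a word $u$ is the sum, over all factorizations $u=u'eu''$, of the terms
$$(-1)^{|u'|}\,\theta(u')\,\kappa\,\theta(u'')=(-1)^{|u'|}\,\theta_{11}(u')\,\kappa\,\varepsilon(u'').$$
Such a term vanishes unless $u''$ is empty. Since $\rho(X_1)\subset E$, it follows that
$$\theta(Du)-d\theta(u)=(-1)^{|u|}\,\psi(\nabla\Cob(\rho)u)\,\kappa .$$
Thus $u\mapsto(-1)^{|u|+1}\theta_{13}(u)$ is the required null-homotopy.
\end{proof}

Combining Theorem \ref{null} with Proposition \ref{classes}(iii), we obtain the following.

\begin{corollary}\label{vanish}
In $H^*(\Omega X)$ we have $p\,\rho^*\xi=0$ and $(\rho^*\xi)^p=0$.
\end{corollary}

From now on we regard $x$ as an element of $H_{2n}(\Omega X;\F_p)$, and put $m=2np$.

\begin{proposition}\label{spherical}
There is a class $\tau\in\pi_{m-1}(\Omega X)$ with $\bar h(\tau)=\beta(x^p)$.
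\end{proposition}

\begin{proof}
We compute in $H_*(\Omega X;\F_p)$, writing $b,c,g,s,t$ also for their images under $\bar h$. Let $j:Y\to X$ be the inclusion of $*\times Y$. For a primitive class $v\in H_*(\Omega E;\F_p)$ of even degree, put $v^\circ=j_*f_*v$. Since $v$ is primitive, the graph of $f$ sends it to $v+v^\circ$.

In the loop space homology of a product, classes coming from different factors commute. The three pieces of $X_0$ therefore give, for any two such classes $v$ and $v'$,
$$[v',v^\circ]=0,\qquad [v+v^\circ,t]=0,\qquad [v,s]=0 .$$
Let $v_1,\dots,v_k$ be such classes. Since $g=[t,s]$, we obtain
\begin{equation}\label{transfer}
\ad(v_1)\cdots\ad(v_k)\,g=[\ad(v_1)\cdots\ad(v_k)\,t,\,s]=(-1)^k[\ad(v_k^\circ)\cdots\ad(v_1^\circ)\,t,\,s].
\end{equation}
For the second equality, replace $\ad(v_k)t$ by $-\ad(v_k^\circ)t$, move $\ad(v_k^\circ)$ to the left past the other operators, and repeat.

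By \eqref{cmn} and Proposition \ref{classes}(i),
$$\beta(x^p)=\ad(x)^{p-1}\ad(c)\ad(b)^{p+1}\ad(c)\,g .$$
Apply \eqref{transfer} with $k=2p+2$. The classes $x^\circ$, $b^\circ$ and $c^\circ$ are the images under $\bar h$ of the homotopy classes $j_*z$, $j_*b$ and $j_*c$. Hence $\beta(x^p)=\bar h(\tau)$ for the iterated Samelson product
\[\tau=[\ad(j_*c)\ad(j_*b)^{p+1}\ad(j_*c)\ad(j_*z)^{p-1}\,t,\,s].\qedhere\]
\end{proof}

\begin{proposition}\label{nottorsion}
If $\sigma\in\pi_{m-1}(\Omega X)$ has finite order, then $\bar h(\sigma)\neq\beta(x^p)$.
\end{proposition}

\begin{proof}
Form the mapping cones
$$C_X=\Omega X\cup_\sigma e^m,\qquad C_Y=\Omega Y\cup_{\rho_*\sigma}e^m,$$
and write $\rho:C_X\to C_Y$ for the induced map. Since $m>2n+1$, attaching these cells does not change cohomology in degree $2n$. So we may regard $\xi$ as a class on $C_Y$, and $p\,\rho^*\xi=0$ on $C_X$ by Corollary \ref{vanish}.

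We first show that $(\rho^*\xi)^p=0$ on $C_X$. Consider the exact sequence
$$H^{m-1}(\Omega X)\to H^m(C_X,\Omega X)=\Z\to H^m(C_X)\to H^m(\Omega X).$$
The first map is evaluation on the torsion class $h(\sigma)$, so it is zero. The kernel of the last map is therefore torsion-free. The class $(\rho^*\xi)^p$ lies in this kernel by Corollary \ref{vanish}, and it is killed by $p$. Hence it vanishes.

Next we show that $\xi^p$ is divisible by $p$ on $C_Y$. The free abelian group $U$ is spanned by products of spherical classes, and the top cell of a product of spheres splits off after one suspension. So $\Sigma\Omega Y$ has free homology spanned by spherical classes, and is homotopy equivalent to a wedge of spheres. The suspension of $\xi$ is thus pulled back along a map $\Sigma\Omega Y\to S^{2n+1}$. This extends to a map
$$\Sigma C_Y\to S^{2n+1}\cup e^{m+1}$$
to a complex with two cells of positive dimension. If $p$ is odd then $n=p+5$ is even, so it is not a power of $p$, and $\mathcal P^n$ is decomposable by the Adem relations. If $p=2$, the same holds for $Sq^{2n}=Sq^{14}$. This operation therefore vanishes on the two-cell complex, and hence on the mod $p$ reduction of $\xi\in H^{2n}(C_Y)$. Its value on that class is the $p$-th power. Thus $\xi^p=p\,\Gamma$ for some $\Gamma\in H^m(C_Y)$.

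The class $h(z)$ is primitive of even degree, so $\langle\xi^p,h(z)^p\rangle=p!\,\langle\xi,h(z)\rangle^p=\pm p!$. Hence $\langle\Gamma,h(z)^p\rangle=\pm(p-1)!$. Since $\rho_*(x^p)=\bar h(z)^p$, we get
\begin{equation}\label{pair}
\langle\rho^*\Gamma,x^p\rangle\neq0\quad\text{in }\F_p .
\end{equation}
On the other hand, $p\,\rho^*\Gamma=(\rho^*\xi)^p=0$. So the mod $p$ reduction of $\rho^*\Gamma$ equals $\beta\chi$ for some $\chi\in H^{m-1}(C_X;\F_p)$. By \eqref{pair} we have $\langle\chi,\beta(x^p)\rangle\neq0$. Thus $\beta(x^p)$ has non-zero image in $H_*(C_X;\F_p)$, whereas $\bar h(\sigma)$ has image zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tau$ be as in Proposition \ref{spherical}. Localization at $p$ does not change mod $p$ homology, and every torsion element of $\pi_*(\Omega X)\otimes\Z_{(p)}$ comes from a torsion element of $\pi_*(\Omega X)$. So Proposition \ref{nottorsion} also holds $p$-locally.

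(a) Suppose that $\Omega X_{(p)}\simeq Z\times Z'$ as in the statement. Write $\tau=\tau_1+\tau_2$ with $\tau_1\in\pi_*(Z)$ and $\tau_2\in\pi_*(Z')$. Projecting the equation $\bar h(\tau)=\beta(x^p)$ to $Z$ shows that $\bar h(\tau_1)$ lies in the image of the Bockstein of $Z$. That Bockstein is zero, because the homology of $Z$ has no $p$-torsion. Hence $\bar h(\tau_2)=\beta(x^p)$. Since $\tau_2$ has finite order, this contradicts Proposition \ref{nottorsion}.

(b) The class $\beta(x^p)$ is the reduction of an integral torsion class. So $h(\tau)=p\,\zeta$ for some $\zeta\in H_*(\Omega X;\Z_{(p)})/\mathrm{torsion}$, and $\zeta$ is primitive because $p\,\zeta$ is. Suppose that $\zeta=h(\alpha)$ with $\alpha\in\pi_*(\Omega X)\otimes\Z_{(p)}$. The rational Hurewicz map of a loop space is injective \cite{MiMo65}, so $\tau-p\alpha$ has finite order. But $\bar h(\tau-p\alpha)=\beta(x^p)$, which again contradicts Proposition \ref{nottorsion}.

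These arguments use only Propositions \ref{spherical} and \ref{nottorsion}. By naturality, both propositions pass to any simply connected finite complex having $X$ as a homotopy retract. Embed an $18$-dimensional finite simplicial complex homotopy equivalent to $X$ in $\mathbb R^{40}$, and let $W$ be a smooth regular neighborhood. By general position, the inclusion $\partial W\to W\simeq X$ is $21$-connected. Hence the closed manifold $\partial W$ is simply connected and has $X$ as a homotopy retract.
\end{proof}

\begin{thebibliography}{MiMo65}

\bibitem[Ad56]{Ad56} J. F. Adams, \textit{On the cobar construction}, Proc. Nat. Acad. Sci. U.S.A. 42 (1956).

\bibitem[An86]{An86} D. J. Anick, \textit{A loop space whose homology has torsion of all orders}, Pacific J. Math. 123 (1986).

\bibitem[An89a]{An89a} D. J. Anick, \textit{Homotopy exponents for spaces of category two}, Lecture Notes in Math. 1370, Springer, 1989.

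\bibitem[An89b]{An89b} D. J. Anick, \textit{Hopf algebras up to homotopy}, J. Amer. Math. Soc. 2 (1989).

\bibitem[An92]{An92} D. J. Anick, \textit{Single loop space decompositions}, Trans. Amer. Math. Soc. 334 (1992).

\bibitem[Av86]{Av86} L. L. Avramov, \textit{Torsion in loop space homology}, Topology 25 (1986).

\bibitem[CMN79]{CMN79} F. R. Cohen, J. C. Moore and J. A. Neisendorfer, \textit{Torsion in homotopy groups}, Ann. of Math. 109 (1979).

\bibitem[Fo53]{Fo53} R. H. Fox, \textit{Free differential calculus. I}, Ann. of Math. 57 (1953).

\bibitem[FGL86]{FGL86} R. Fr\"oberg, T. Gulliksen and C. L\"ofwall, \textit{Flat families of local, Artinian algebras with an infinite number of Poincar\'e series}, Lecture Notes in Math. 1183, Springer, 1986.

\bibitem[Ha92]{Ha92} S. Halperin, \textit{Universal enveloping algebras and loop space homology}, J. Pure Appl. Algebra 83 (1992).

\bibitem[Hi61]{Hi61} G. Higman, \textit{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A 262 (1961).

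\bibitem[McWi86]{McWi86} C. A. McGibbon and C. W. Wilkerson, \textit{Loop spaces of finite complexes at large primes}, Proc. Amer. Math. Soc. 96 (1986).

\bibitem[MiMo65]{MiMo65} J. W. Milnor and J. C. Moore, \textit{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem[Ri19]{Ri19} M. Rivera, \textit{Adams' cobar construction revisited}, arXiv preprint, 2019.

\bibitem[RiZe18]{RiZe18} M. Rivera and M. Zeinalian, \textit{Cubical rigidification, the cobar construction and the based loop space}, Algebr. Geom. Topol. 18 (2018).

\bibitem[Sc03]{Sc03} J. A. Scott, \textit{A torsion-free Milnor--Moore theorem}, J. London Math. Soc. (2) 67 (2003).

\bibitem[StVy25]{StVy25} L. Stanton and F. Vylegzhanin, \textit{Anick's conjecture for polyhedral products}, arXiv preprint, 2025.

\end{thebibliography}

\end{document}
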